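\documentclass[reqno,11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\usepackage[text={33pc,605pt},centering]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\Ex}{\mathrm E}
\newcommand{\cK}{\mathcal K}
\newcommand{\ve}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\la}{\lambda}
\newcommand{\ga}{\gamma}
\newcommand{\tD}{\widetilde D}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title[Heat kernel and metric for the Liouville speed measure]
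{Heat kernel estimates and Varadhan's formula for Brownian motion with Liouville speed measure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the off-diagonal decay of the heat kernel of planar Brownian motion whose speed measure is the $\ga$-Liouville measure, for every $\ga\in(0,2)$. The intrinsic metric of this process vanishes, and the Liouville quantum gravity metric $D$, of dimension $d$, takes its place. We show that almost surely $-\log p_t(x,y)$ is comparable to $(D(x,y)^d/t)^{1/(d-1)}$, with deterministic constants, once $D(x,y)$ exceeds $t^{1/d}$ by a power of $\log(1/t)$. We also prove Varadhan's formula: the ratio of the two quantities converges in probability to a constant as $t\to0$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $h$ be a whole-plane Gaussian free field (GFF), let $\ga\in(0,2)$, and let $\mu=e^{\ga h}\,dx$ be the associated Liouville measure on $\C$, see \cite{DS11}. Given a planar Brownian motion $W$, let $F$ be its positive continuous additive functional with Revuz measure $\mu$. The process $X_t=W_{F^{-1}(t)}$ is the \emph{Liouville Brownian motion} of \cite{GRV16,Be15}. It is Brownian motion with \emph{speed measure} $\mu$: its Dirichlet form is the classical one, considered on $L^2(\mu)$. We denote its heat kernel with respect to $\mu$ by $p_t(x,y)$.

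For random walks with conductances $\omega$ and a general speed measure $\theta$, Andres, Deuschel and Slowik \cite{ADS19} proved Gaussian-type upper bounds under an integrability condition on $\omega$ and $\theta$. Their bounds are expressed in the intrinsic metric, which gives an edge the length $(1\wedge\theta/\omega)^{1/2}$. They come without a matching lower bound. This raises the question of which metric an irregular speed measure really induces, in the sense that it describes the heat kernel from both sides. The Liouville measure is a prominent test case, and it lies beyond all integrability conditions. Since $\mu$ is singular, the constraint $|\nabla\psi|^2dx\le\mu$ forces $\psi$ to be constant, so the intrinsic metric is identically zero, cf.\ \cite{GRV14}.

The natural substitute is the Liouville quantum gravity metric $D$ constructed in \cite{DDDF20,GM21}. Its formal line element is $e^{\ga h/d}|dx|$, where $d=d_\ga>2$ is the dimension exponent of \cite{DZZ19,DG20}. Its construction makes no reference to the diffusion. Our main result, Theorem~\ref{thm:hk} below, states that for all $\ga\in(0,2)$ and $x\ne y$,
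\begin{equation}\label{eq:varadhan}
 \lim_{t\to0}\;t^{1/(d-1)}\log p_t(x,y)\;=\;-\kappa_*\,D(x,y)^{d/(d-1)}
\end{equation}
in probability and locally uniformly, with a deterministic $\kappa_*\in(0,\infty)$. This is the analogue of Varadhan's formula \cite{Va67} on Riemannian manifolds, which has the same form with $d=2$. The theorem also gives almost sure upper and lower bounds of this order.

Off-diagonal estimates in terms of the Euclidean distance, with exponents that do not match, were obtained in \cite{MRVZ16,AK16}. Ding, Zeitouni and Zhang \cite{DZZ19} showed that $-\log p_t(x,y)=t^{-1/(d-1)+o(1)}$ for fixed $x\neq y$, a statement that does not detect the metric. For the single value $\ga=\sqrt{8/3}$, Andres, Kajino, Kavvadias and Miller \cite{AKKM25} proved two-sided bounds in terms of $D$ with polylogarithmic corrections in the exponent. To our knowledge, neither \eqref{eq:varadhan} nor its version up to constant factors was known for any $\ga$. On deterministic fractals such as the Sierpi\'nski gasket the corresponding limit does not exist \cite{Ku97}.

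As in the theory of Brownian motion in a random potential \cite{Sz98}, we regard the logarithm of the resolvent kernel as a distance. Our second main result, Theorem~\ref{thm:dist}, shows that this distance converges to a multiple of $D$ after rescaling. The proof has two parts. First, we tile the plane by squares whose size is set by the loops of $D$-length $\de$. A Peierls argument, run over all Euclidean scales at once, shows that along \emph{every} path most tiles are typical. This gives the comparison up to constants. Second, we show that the optimal upper and lower constants agree. Otherwise a geodesic would pass through shortcuts in a positive proportion of its tiles, and the upper constant could be improved.

Subdivisions into squares of equal quantum size appear in \cite{DS11,DZZ19}, and detours around bad clusters in \cite{AP96}. The idea of comparing optimal Lipschitz constants, and of steering a geodesic through a shortcut by adding a bump function, is due to Gwynne and Miller \cite{GM21}. Our counting argument is modelled on that of Ding and Gwynne \cite{DG23}, and has a precursor in \cite{BK93}. The new ingredient is the tiling, which yields the exact power of $t$ and makes the counting argument short.

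Section~\ref{sec:dist} contains the comparison of the two distances, and Section~\ref{sec:hk} the heat kernel bounds. The letter $C$ denotes a finite constant whose value may vary, and $\log^k u$ means $(\log u)^k$. In almost sure statements, the threshold implicit in ``for all small $\ve$'' may depend on $h$ and on the compact set considered. All $\sigma$-fields are completed.

\section{Comparison result for the Green distance and its sharp form}\label{sec:dist}

\subsection{Preliminaries}
We write $B(z,r)$ for the open Euclidean disc, $B_r=B(0,r)$, and $aB$ for the disc concentric with $B$ and $a$ times as large. The symbols $\diam$ and $\dist$ refer to the Euclidean metric. Let $h_r(z)$ be the circle average of $h$ and put $\hat h=h-h_1(0)$. The additive constant $h_1(0)$ may be any real random variable. Set $\xi=\ga/d$ and $Q=2/\ga+\ga/2$. We denote $D$-length by $\len$, and by $D(\cdot,\cdot\,;U)$ the infimum of the lengths of paths in an open set $U$. We use the following known facts.

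\begin{enumerate}[(F1)]
\item $D$ is a geodesic metric inducing the Euclidean topology, and $D$-bounded sets are relatively compact. The measure $\mu$ has full support. Both $D(\cdot,\cdot\,;U)$ and $\mu|_U$ are determined by $h|_U$. Adding a continuous function $f$ to $h$ multiplies $\mu$ by $e^{\ga f}$ and the length element by $e^{\xi f}$.
\item The field $h^{z,r}=h(z+r\,\cdot)-h_r(z)$ has the law of $\hat h$. With $w=r^{\xi Q}e^{\xi h_r(z)}$, the map $u\mapsto z+ru$ carries $wD_{h^{z,r}}$ to $D$ and $w^d\mu_{h^{z,r}}$ to $\mu$.
\item There is $\chi>0$ such that a.s., locally uniformly in $u,v$ and $r\le1$,
\[
 \mu(B(u,r))\le Cr^\chi,\qquad D\big(u,v;B(u,2|u-v|)\big)\le C|u-v|^\chi .
\]
\item Given $\hat h$ outside $B_1$, its restriction to $B_1$ is the sum of a harmonic function $\mathfrak h$ and an independent zero-boundary GFF. Call this conditional law $\Pi$. By the Cameron--Martin theorem, for $f\in C_c^\infty(B_1)$ with Dirichlet norm $\|f\|_\nabla$ and any event $\mathsf E$,
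\[
 \Pi[\hat h\in\mathsf E]\;\ge\;e^{-\|f\|_\nabla^2}\,\Pi[\hat h+f\in\mathsf E]^2 .
\]
\end{enumerate}
For (F1) and (F2) see \cite{DS11}, \cite[Theorem~1.2]{GM21} and \cite[Lemma~3.8]{DFGPS20}. For (F3) see \cite[Theorem~2.2]{GRV16} and \cite[Lemma~3.20]{DFGPS20}. Local statements proved for the massive GFF carry over to $h$ by absolute continuity.

Let $\Ex_x$ be the expectation over $W$ started at $x$, and $\tau_U$ the exit time from $U$. For bounded open $U$, the process $X$ killed outside $U$ has a continuous symmetric heat kernel $p^U_t$, see \cite{AK16}, and $p_t$ is the increasing limit of $p_t^{B_n}$. The resolvent kernel $g^U_\la=\int_0^\infty e^{-\la t}p^U_t\,dt$ is the Green function of $-\frac12\Delta+\la\mu$ in $U$. We extend it by zero, and drop the index $U$ if $U=\C$. By the strong Markov property, for $V\subset U$,
\begin{equation}\label{eq:markov}
 g^U_\la(x,y)=g^V_\la(x,y)+\Ex_x\big[e^{-\la F_{\tau_V}}g^U_\la(W_{\tau_V},y)\big].
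\end{equation}
Throughout, $\la$ and $\ve$ are related by $\la=\ve^{-d}$. The \emph{Green distance} is
\[
 D^\ve_U(x,y)=\ve\log^+\frac1{g^U_\la(x,y)},\qquad D^\ve=D^\ve_\C .
\]
It is determined by $h|_U$, decreasing in $U$ and increasing in $\mu$. The change of coordinates in (F2) carries $wD^{\ve/w}$ to $D^\ve$. Moreover,
\begin{equation}\label{eq:const}
 D^\ve_{h+a}=e^{\xi a}D_h^{\ve e^{-\xi a}}\quad(a\in\mathbb R),\qquad
 \ve^{-1}D^\ve\ \text{ is nonincreasing in }\ve .
\end{equation}

\begin{theorem}\label{thm:dist}
There are constants $c_1,c_2,\kappa\in(0,\infty)$, depending only on $\ga$, such that the following hold for every compact $\cK\subset\C$.
\begin{enumerate}[(i)]
\item Almost surely, for all small $\ve$ and all $x,y\in\cK$,
\[
 c_1D(x,y)-\ve\log^7(1/\ve)\;\le\;D^\ve(x,y)\;\le\;c_2D(x,y)+\ve\log^7(1/\ve).
\]
\item As $\ve\to0$, $\sup_{\cK\times\cK}|D^\ve-\kappa D|\to0$ in probability.
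\end{enumerate}
\end{theorem}

We begin with some potential theory. Put $\beta=2(d+1)/\chi$ and, for a disc $B$ of radius $r$,
\[
 k(B)=\sup_{u\in B}\int_B\log^2\frac{6r}{|u-v|}\,\mu(dv).
\]
By (F3), $k(B)\le Cr^\chi$ locally uniformly.

\begin{lemma}\label{lem:pot}
Almost surely the following hold, also with $h+f$ in place of $h$ for continuous $f$. Let $\cK\subset U$ be compact.
\begin{enumerate}[(i)]
\item If $\overline B\subset U\setminus\{y\}$ and $\la k(B)\le K$, then $\sup_{\frac12B}g^U_\la(\cdot,y)\le C(K)\inf_{\frac12B}g^U_\la(\cdot,y)$.
\item $g_\la(x,y)\le C(1+\log^+(1/|x-y|))$ for $\la\ge1$, $y\in\cK$ and $x\in\C$.
\item For all small $\ve$ and $x,y,z\in\cK$ we have $g^U_\la(x,y)\ge1/C$ if $|x-y|\le6\ve^\beta$, and
\begin{equation}\label{eq:triangle}
 D^\ve_U(x,y)\le D^\ve_U(x,z)+D^\ve_U(z,y)+\ve\log(1/\ve).
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $P$ be the Poisson kernel of $B$. For $z\in\frac12B$ and $\zeta\in\partial B$,
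\[
 \Ex_z[F_{\tau_B}\mid W_{\tau_B}=\zeta]=\int_Bg^B_0(z,v)\frac{P(v,\zeta)}{P(z,\zeta)}\,\mu(dv)\le Ck(B).
\]
By \eqref{eq:markov} and Jensen's inequality, $g^U_\la(\cdot,y)$ is comparable on $\frac12B$ to a positive harmonic function on $B$.

(ii) Let $\cK\subset B_n$, let $V\supset B_{3n}$ be a disc, and put $m=\sup_{\partial B_{2n}}g^V_1(\cdot,y)$. By \eqref{eq:markov}, $g_1^V(\cdot,y)\le m$ outside $B_{2n}$, and $g^V_1(x,y)\le g_0^{B_{3n}}(x,y)+m\,\Ex_x[\exp(-F_{\tau_{B_{3n}}})]$ for $x\in B_{3n}$. The last expectation is bounded away from $1$ on $\partial B_{2n}$. Hence $m$ is bounded uniformly in $V$, and we let $V\uparrow\C$.

(iii) Put $r=\ve^\beta$ and $B=B(y,12r)$. The resolvent identity gives $g^B_\la\ge g^B_0-\la k(B)$, and $\la k(B)\to0$. This is the first claim. Together with (i), it shows that moving one argument by at most $2r$ changes $D^\ve_U$ by at most $C\ve$. So for \eqref{eq:triangle} we may assume $x,y\notin\overline B(z,2r)$. Let $T$ be the hitting time of $\overline B(z,r)$ and $q=\Ex_x[e^{-\la F_T};T<\tau_U]$. Then $g^U_\la(x,z)\le Cq\log(1/\ve)$ by (ii), and $g^U_\la(x,y)\ge q\,g^U_\la(z,y)/C$ by (i).
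\end{proof}

In particular, by \eqref{eq:markov}, for $V\subset U$, $v\in\cK$ and small $\ve$,
\begin{equation}\label{eq:hit}
 \Ex_x\big[e^{-\la F_{\tau_V}};\,|W_{\tau_V}-v|\le2\ve^\beta\big]\le C\,g^U_\la(x,v).
\end{equation}

\subsection{A tiling adapted to the metric}
A \emph{square} is a closed dyadic square. A square $S$ with centre $z_S$ and side $s_S$ determines the disc $B_S=B(z_S,10s_S)$, so that $S\subset\frac18B_S$. Let $h_S$ and $w_S$ be the field and the weight that (F2) attaches to $B_S$. An event $\mathsf E$ is \emph{local} if it is determined by $\hat h|_{B_3}$. We then write $\mathsf E_S=\{h_S\in\mathsf E\}$.

\begin{lemma}\label{lem:dec}
If $\mathsf E$ is local and the discs $3B_{S_1},\dots,3B_{S_n}$ are disjoint, then $\PP[\bigcap_i\mathsf E_{S_i}]\le\PP[\mathsf E]^{n/2}$.
\end{lemma}

\begin{proof}
Let $\phi_i\in C_c^\infty(3B_{S_i})$ have integral zero. Given $v$ of finite Dirichlet energy, extend its restriction to $3B_{S_i}$ by inversion in the boundary circle to a function $v_i$. Inversion preserves the energy, so $\sum_i\|v_i\|_\nabla^2\le2\|v\|_\nabla^2$. Since $\Var(h,\phi)^{1/2}=\sup_{\|v\|_\nabla\le1}\int v\phi$ and $\int v\phi_i=\int v_i\phi_i$, the Cauchy--Schwarz inequality gives
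\[
 \Var\sum_i(h,\phi_i)\le2\sum_i\Var(h,\phi_i).
\]
By \cite[Theorem~1]{CDP15}, if the covariance matrix of a centred Gaussian vector $(Y_1,\dots,Y_n)$ is at most twice its block diagonal part, then $\EE\prod_if_i(Y_i)\le\prod_i\EE[f_i(Y_i)^2]^{1/2}$ for $f_i\geq0$. The event $\mathsf E_{S_i}$ is determined by the variables $(h,\phi_i)$, so the claim follows by finite-dimensional approximation.
\end{proof}

Fix $M<\infty$, points $x,y\in B_M$ and a small $\de>0$. Set $L=10^5$ and
\begin{gather*}
 r_0=\de^\beta,\qquad N=\log^2(1/\de),\qquad \Lambda=\log^6(1/\de),\\
 \varrho(z)=N^{-1}\max\big\{r_0,\,|z-x|\wedge|z-y|\big\}.
\end{gather*}
The \emph{filling} of a continuum is the complement of the unbounded component of its complement. A loop \emph{surrounds} the points of its filling. Call a loop $\ell$ \emph{admissible} if $\len\ell\le\de$ and $\diam\ell\le\min_\ell\varrho$. In that case $\diam\ell\le2\varrho(z)$ for each $z$ surrounded by $\ell$. Define
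\[
 R(z)=\sup\{\dist(z,\ell):\ \ell\text{ is admissible and surrounds }z\}.
\]
This is a supremum of $1$-Lipschitz functions, so it is $1$-Lipschitz, and $R\le2\varrho$. Joining twenty equally spaced points of a small circle by means of (F3) shows that $R>0$ everywhere, and that $R\ge r_0/(12N)$ on $B_{M+1}$ for small $\de$.

The \emph{cells} are the maximal squares $S$ with $Ls_S\le\min_SR$. They form a locally finite tiling of the plane, and
\begin{equation}\label{eq:whitney}
 Ls_S\le R(z)\le3Ls_S\quad(z\in S),\qquad \diam B_S\le\varrho(z_S).
\end{equation}
If $S,S'$ are cells and $200B_S$ meets $200B_{S'}$, then $s_S<4s_{S'}$ by the Lipschitz property. So each disc $200B_S$ meets boundedly many others. We refer to this as \emph{bounded overlap}. The sides of the cells meeting $B_M$ lie in $[\de^{\beta+1},1/10]$.

Call a cell \emph{capped} if $20Ls_S>\varrho(z_S)$. The number of capped cells meeting $B_M$ is at most $C\int_{B_{M+1}}\varrho^{-2}\le\Lambda/2$. A family of cells is \emph{connected} if its union is connected.

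\begin{prop}\label{prop:cells}
For every $\eta\in(0,\frac12]$ there exist $p>0$ and $K<\infty$ with the following property. Let $\mathsf E$ be a local event with $\PP[\mathsf E]\ge1-p$. Almost surely, for every $M$, all small $\de$ and all $x,y\in B_M$, the cells can be classified as good or bad in such a way that:
\begin{enumerate}[(i)]
\item If $S$ is good, then $\mathsf E_S$ occurs, $w_S\le K\de$ and $k(B_S)\le K\de^d$. If $S$ is good and not capped, then also $w_S\ge\de/K$ and $D(\partial\frac18B_S,\partial\frac14B_S)\ge\de/K$.
\item A connected family of $n\ge\log^{3/2}(1/\de)$ cells, one of which meets $B_M$, contains at most $\eta n$ bad cells.
\end{enumerate}
\end{prop}

\begin{proof}
The constant $p$ is chosen in Step~3. Call a square $S$ \emph{regular} if $h_S$ satisfies
\[
 \sup_{u,v\in\overline B_{1/2}}D(u,v;B_1)\le K_0,\qquad D(\partial B_{1/8},\partial B_{1/4})\ge1/K_0,\qquad k(B_1)\le K_0,
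\]
where $K_0$ is so large that this has probability at least $1-p$. If two regular squares of equal size share a side, then $\frac14B_{S'}\subset\frac12B_S$, and hence $w_{S'}\le K_0^2w_S$.

We measure the distance between squares of equal size in \emph{steps}, meaning the $\ell^\infty$-distance of the centres divided by the side. A cell $S$ is \emph{good} if
\begin{enumerate}[(a)]
\item $\mathsf E_S$ occurs and all squares within $1000$ steps of $S$ are regular, and
\item any two irregular squares within $10L$ steps of $S$ are less than $500$ steps apart.
\end{enumerate}

\emph{Step 1: proof of (i).} Let $S$ be good and $s=s_S$. The irregular squares within $10L$ steps of $S$ lie in a rectangle $\mathcal R$ with sides at most $500s$, which does not contain $S$. Every square $S'$ within $10L$ steps and outside $\mathcal R$ can be reached from $S$ through regular squares. Hence $w_{S'}/w_S$ is bounded above and below in terms of $K_0$.

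By \eqref{eq:whitney} there is an admissible loop surrounding $z_S$ at a distance between $Ls/2$ and $3Ls$. Its diameter is at least $Ls$. It therefore visits one of the squares $S'$ just considered and leaves $B_{S'}$. Thus $\de\ge w_{S'}/K_0$, which gives $w_S\le K\de$.

One of the two circuits formed by the squares at exactly $4L$ and exactly $5L$ steps from $S$ avoids $\mathcal R$. Join consecutive centres in it by paths in the corresponding discs. This gives a loop of length at most $C(K_0)w_S$ and diameter at most $15Ls$, which surrounds $z_S$ at a distance larger than $3Ls\geq R(z_S)$. So this loop is not admissible. If $S$ is not capped, the diameter condition holds, and therefore $C(K_0)w_S>\de$. The remaining claims follow from the regularity of $S$ and (F2).

\emph{Step 2: disjoint witnesses.} Call a square $S'$ \emph{defective} if it is irregular or $\mathsf E_{S'}$ fails. We claim that, given $m$ bad cells, there are at least $c_0m$ defective squares $S'$ with disjoint discs $3B_{S'}$, each within $10L$ steps of one of these cells. Here $c_0>0$ is an absolute constant.

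A cell $S$ violating (a) has a defective square with $3B_{S'}\subset200B_S$. For such cells the claim follows from bounded overlap.

A cell violating (b) comes with two irregular squares $S',S''$ at least $500$ steps apart. Go through these cells in order of increasing size. Select one of the discs $3B_{S'}$, $3B_{S''}$ if it is disjoint from all discs selected before, and reject the cell if neither is. Let $P$ be the set of centres of the selected discs. If a cell $S$ of side $s=2^{-j}$ is rejected, then $P$ has two points within $15Ls$ of $z_S$ that are at least $380s$ apart.

Choose maximal $2^{-j}$-separated sets $P_j\subset P$, increasing in $j\in\mathbb Z$, and fix $i$ with $2^i>32L$. For $S$ as above, the disc $B(z_S,16Ls)$ contains at least two points of $P_j$ and at most one of $P_{j-i}$. Charge $S$ to a point of $P_j\setminus P_{j-i}$ in this disc. A given point is charged for at most $i$ values of $j$, and boundedly often for each. So at most $C|P|$ cells are rejected, which proves the claim.

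\emph{Step 3: proof of (ii).} Consider the graph of all squares, in which two squares are adjacent if they intersect and their sides differ by a factor of at most $4$. It is deterministic and has bounded degree, and connected families of cells are connected in it.

Fix a square. There are at most $C^n$ ways to choose a connected set of $n$ squares containing it, together with a family of squares within $10L$ steps of members of this set. By Lemma~\ref{lem:dec}, a given family of at least $c_0\eta n$ squares with disjoint discs $3B_{S'}$ is entirely defective with probability at most $(2p)^{c_0\eta n/2}$. Choose $p$ such that $C(2p)^{c_0\eta/2}\le e^{-1}$.

Now sum over $n\ge4j$ and over the $O(j^24^j)$ initial squares that meet $B_j$ and have side in $[2^{-j},1]$. The result is summable in $j$. The Borel--Cantelli lemma and Step~2, with $j=\lceil(\beta+1)\log_2(1/\de)\rceil$, give (ii).
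\end{proof}

The tiling itself does not depend on $\eta$ or $\mathsf E$. Note also that in a connected family of $n$ cells meeting $B_M$, all but $\eta n+\Lambda$ are good and not capped.

From now on, given a compact set $\cK\subset\C$, we take $M$ so large that $\cK\subset B_{M-3}$ and $D(\cK,\C\setminus B_{M-3})>\sup_{\cK\times\cK}D$. For $x,y\in\cK$ put
\[
 \mathcal T=\overline B(y,2r_0)\cup(\C\setminus B_{M-2}).
\]

\begin{lemma}\label{lem:count}
There is $C_1=C_1(\ga)\geq1$ such that a.s., for all small $\de$ and $x,y\in\cK$, the following holds. Let $Y\subset B_M$ be a connected set containing $x$. Suppose that $Y$ is the union of the closed discs $\overline B_S$ of $m$ cells and of at most $m+1$ paths of total length $l$. Then:
\begin{enumerate}[(i)]
\item $Y$ meets at most $C_1(l/\de+m+\Lambda)$ cells.
\item If $Y$ meets $\mathcal T$, then $D(x,y)\le l+(m+1)\de$.
\end{enumerate}
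\end{lemma}

\begin{proof}
(i) Use Proposition~\ref{prop:cells} with $\eta=\frac12$ and the sure event. If $Y$ meets $n$ cells, at least $n/2-\Lambda$ of them are good and not capped. At most $C(m+1)$ cells $S$ meet one of the $m$ discs or have the starting point of one of the paths in $B_S$. For each remaining good uncapped cell, one of the paths spends length at least $\de/K$ in $B_S$. Bounded overlap gives the claim.

(ii) Let $z\in Y\cap\mathcal T$ and $\psi=D(x,\cdot)\wedge D(x,y)$. By (F3), $\psi(z)\ge D(x,y)-\de$. Consider one of the $m$ discs on which $\psi$ oscillates by more than $\de$. By \eqref{eq:whitney} it is surrounded by an admissible loop $\ell$, with filling $H$ say. The set $H$ contains neither $x$ nor $z$. Otherwise it would either have diameter at most $r_0$, or lie outside $B_{M-3}$, where $\psi$ is constant, and both cases contradict the choice of the disc.

For each such disc in turn, replace $Y$ by $(Y\setminus H)\cup\ell$ if $Y$ meets $H$. As $\partial H\subset\ell$, the set remains a continuum containing $x$ and $z$. In the end it is covered by the paths and by $m$ sets on each of which $\psi$ oscillates by at most $\de$. Its image under $\psi$ thus has Lebesgue measure at most $l+m\de$, and it contains $[0,\psi(z)]$.
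\end{proof}

\subsection{Upper and lower bounds on $D^\ve$}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:dist}(i)]
Take $\de=\ve$, and use Proposition~\ref{prop:cells} with $\eta=\frac12$ and the sure event. By Lemma~\ref{lem:pot}(iii) we may assume $|x-y|>6r_0$. Let $\pi$ be a geodesic from $x$ to $y$. A \emph{cluster} is a connected component of the union of the bad cells. Let $\mathcal A$ consist of the cells that meet $\pi$ or belong to a cluster meeting $\pi$. This family is connected, and those of its cells that miss $\pi$ are bad. By Proposition~\ref{prop:cells}(ii) and Lemma~\ref{lem:count}(i),
\[
 |\mathcal A|\le C\big(D(x,y)/\ve+\Lambda\big).
\]

The fillings of the clusters meeting $\pi$ are pairwise disjoint or nested. The boundary of each is connected and is covered by good cells touching the cluster. Each such cluster has fewer than $N/2$ cells. So if its filling contains $x$ or $y$, then its diameter $\Delta$ satisfies $\Delta\le\frac12\max\{\Delta,r_0\}$ by \eqref{eq:whitney}, that is, $\Delta\le r_0/2$.

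Replace the part of $\pi$ in each maximal filling by the boundary of that filling. We obtain a chain of at most $C|\mathcal A|$ good cells from $B(x,r_0)$ to $B(y,r_0)$. Stop it when it first meets $\overline B(y,2r_0)$. By \eqref{eq:whitney}, all earlier cells satisfy $y\notin\overline B_S$, and they satisfy $\la k(B_S)\le K$ because they are good. Apply Lemma~\ref{lem:pot}(i) in these discs and in $B(x,2r_0)$, and Lemma~\ref{lem:pot}(iii) at the last cell. This gives $g_\la(x,y)\ge\exp(-C|\mathcal A|)$, with $C$ depending only on $\ga$.
\end{proof}

For the lower bound we use a supermartingale form of Davies' perturbation method. For $c>0$ let $\mathsf A(\ve,c)$ be the local event that $\hat h$ satisfies
\[
 \sup_{u\in\overline B_{1/8}}\Ex_u\Big[\exp\Big(-\ve^{-d}F_\tau+\frac c\ve\,D(u,W_\tau;B_{1/2})\Big)\Big]\le1,
 \qquad \tau=\tau_{B_{1/4}} .
\]

\begin{prop}\label{prop:lower}
Let $\eta\le1/(2C_1)$, and let $p,K$ be as in Proposition~\ref{prop:cells}. Suppose that for some $c,\ve_0>0$ the event $\mathsf E=\bigcap_{\ve'\in[\ve_0/K,K\ve_0]}\mathsf A(\ve',c)$ has probability at least $1-p$. Then a.s., for all small $\ve$ and $x,y\in\cK$,
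\[
 D^\ve(x,y)\ge\frac{c}{1+2C_1\eta}\,D(x,y)-\ve\log^7(1/\ve).
\]
\end{prop}

\begin{proof}
Take $\de=\ve/\ve_0$. We may assume $x\notin\mathcal T$. Call a cell \emph{free} if it is bad or capped. A step from $z$ to $z'$ costs nothing if both points lie in $\overline B_S$ for a free cell $S$, and costs $D(z,z')$ otherwise. Let $\phi(z)$ be the infimum of the total cost of a finite sequence of steps from $z$ to $\mathcal T$.

Let $z\in S$ and let $\tau$ be the exit time from $\frac14B_S$. Then
\begin{equation}\label{eq:super}
 \Ex_z\big[e^{-\la F_\tau-c\phi(W_\tau)/\ve}\big]\le e^{-c\phi(z)/\ve}.
\end{equation}
Indeed, if $S$ is free then $\phi(W_\tau)=\phi(z)$. If not, then $h_S\in\mathsf A(\ve/w_S,c)$, and we use $\phi(W_\tau)\ge\phi(z)-D(z,W_\tau)$ together with (F2).

Iterate these exit times, starting from $x$, until the position lies in $\mathcal T$. This happens after finitely many steps, at a time $\sigma$ say. By \eqref{eq:whitney}, the discs used do not meet $B(y,r_0)$. Hence \eqref{eq:markov}, Lemma~\ref{lem:pot}(ii) and \eqref{eq:super} give
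\[
 g_\la(x,y)=\Ex_x\big[e^{-\la F_\sigma}g_\la(W_\sigma,y)\big]\le C\log(1/\de)\,e^{-c\phi(x)/\ve}.
\]

It remains to bound $\phi(x)$ from below. Take a sequence of steps from $x$ to $\mathcal T$. Without increasing the cost, we may use each free disc at most once, merge consecutive paid steps into one geodesic, and stop on first reaching $\mathcal T$. We obtain a set $Y$ as in Lemma~\ref{lem:count}, with $m$ free discs and with $l$ at most the cost. If $Y$ meets $n$ cells, then
\[
 m\le\eta n+\Lambda\quad\text{and}\quad n\le C_1(l/\de+m+\Lambda).
\]
Hence $m\le2C_1\eta\,l/\de+3\Lambda$. By Lemma~\ref{lem:count}(ii), $D(x,y)\le(1+2C_1\eta)\phi(x)+4\Lambda\de$.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:dist}(i)]
Take $\eta=1/(2C_1)$ and $\ve_0=1$. Almost surely, $\Ex_u[\exp(-K^{-d}F_\tau)]$ is bounded away from $1$ for $u\in\overline B_{1/8}$, and $D(\cdot,\cdot\,;B_{1/2})$ is bounded on $\overline B_{1/4}$. So the probability of the event $\mathsf E$ in Proposition~\ref{prop:lower} tends to $1$ as $c\to0$.
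\end{proof}

\subsection{Identification of the limit}
In this subsection we prove Theorem~\ref{thm:dist}(ii). We first describe the limit points of $D^\ve$ for a fixed realisation of the field.

\begin{lemma}\label{lem:limit}
Almost surely, every sequence $\ve\to0$ has a subsequence along which $D^\ve$ converges locally uniformly to a geodesic metric $\tD$ with $c_1D\le\tD\le c_2D$. Along this subsequence the following hold for every bounded open $U$ and all $x_\ve\to x\in U$, $y_\ve\to y\in U$.
\begin{enumerate}[(i)]
\item $D^\ve_U(x_\ve,y_\ve)\to\tD(x,y)$ if $\tD(x,y)<\tD(y,\partial U)$.
\item $\limsup D^\ve_U(x_\ve,y_\ve)\le\tD(x,y;U)$.
\item $\liminf D^\ve_U(x_\ve,y_\ve)\ge\tD(x,y;U')$ if $U$ is a disc and $U'\supset\overline U$ is open.
\end{enumerate}
\end{lemma}

\begin{proof}
By Theorem~\ref{thm:dist}(i) and \eqref{eq:triangle}, the functions $D^\ve$ are asymptotically equicontinuous, and every limit point is a metric between $c_1D$ and $c_2D$. Claim (i) follows from $g^U_\la\le g_\la\le g^U_\la+\sup_{\partial U}g_\la(\cdot,y_\ve)$. Claim (ii) follows from (i) and \eqref{eq:triangle} by subdividing a path in $U$.

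Now let $U$ be a disc and fix a small $s>0$. For $z\in U$ with $|z-y_\ve|\ge2s$, apply \eqref{eq:markov} with $V=B(z,s)\cap U$. Cut $\partial B(z,s)$ into at most $\ve^{-\beta-1}$ arcs of length at most $\ve^\beta$, take the arc with the largest contribution, and use \eqref{eq:hit}. This yields $z'\in\partial B(z,s)\cap U$ with
\[
 g^U_\la(z,y_\ve)\le\ve^{-C}g_\la(z,z')\,g^U_\la(z',y_\ve).
\]
Start at $x_\ve$ and repeat this until a point within $2s$ of $y_\ve$ is reached. By Theorem~\ref{thm:dist}(i), each step lowers $\ve\log(1/g^U_\la(\cdot,y_\ve))$ by an amount that is bounded away from zero as $\ve\to0$. So by (ii) and Lemma~\ref{lem:pot}(ii), the number of steps stays bounded. In the limit we obtain points $x=z_0,\dots,z_n$ in $\overline U$ with $|z_{i+1}-z_i|=s$, $|z_n-y|\le2s$ and
\[
 \sum_i\tD(z_i,z_{i+1})\le\liminf D^\ve_U(x_\ve,y_\ve).
\]
For large $U$ the right-hand side is $\tD(x,y)$, by (i). Thus $\tD$ has approximate midpoints, and as it is proper, it is geodesic. For general $U$, the $\tD$-geodesics joining $z_0,\dots,z_n,y$ stay in $U'$ when $s$ is small. Letting $s\to0$ gives (iii).
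\end{proof}

Let $\kappa_-$ be the largest and $\kappa_+$ the smallest constant such that, for every compact $\cK$,
\begin{equation}\label{eq:kpm}
 \sup_{\cK\times\cK}(\kappa_-D-D^\ve)^+\to0,\qquad
 \sup_{\cK\times\cK}(D^\ve-\kappa_+D)^+\to0\qquad\text{in probability}.
\end{equation}
Then $c_1\le\kappa_-\le\kappa_+\le c_2$. By the monotonicity in \eqref{eq:const}, the convergence in \eqref{eq:kpm} remains valid when $\ve$ is replaced by $a\ve$, uniformly for $a$ in compact subsets of $(0,\infty)$. By the identity in \eqref{eq:const}, $\kappa_\pm$ therefore do not depend on the choice of the additive constant of $h$.

We must show that $\kappa_-=\kappa_+$. \emph{Suppose that this fails, and fix $\kappa_-<c<c'<\kappa_+$.} The next lemma says that shortcuts then occur at all scales.

\begin{lemma}\label{lem:short}
For every $K_1$ there exist $p_1,\ve_1>0$ such that $\Pi[\mathsf A(\ve,c)^{\mathrm c}]\ge p_1$ whenever $\ve\le\ve_1$ and $\sup_{B_{3/4}}|\mathfrak h|\le K_1$.
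\end{lemma}

\begin{proof}
Suppose first that $\PP[\mathsf A(\ve_n,c)]\to1$ along a sequence $\ve_n\to0$. The event $\mathsf A(\ve,c)$ depends only on $\hat h|_{B_{1/2}}$. By (F4), adding a constant to this restriction changes its law in an absolutely continuous way. Hence $\PP[\mathsf A(a\ve_n,c)]\to1$ for every $a>0$. Moreover, $\mathsf A(\ve,c)\subset\mathsf A(a\ve,ac)$ for $a\le1$. Using finitely many values of $a$, we see that the hypothesis of Proposition~\ref{prop:lower} holds for any $\eta$ and any constant smaller than $c$, with $\ve_0=\ve_n$ and $n$ large. Therefore $\kappa_-\ge c$, which is false.

So $\PP[\mathsf A(\ve,c)^{\mathrm c}]\ge2p_0>0$ for all small $\ve$. Choose $K_2$ with $\PP[\sup_{B_{3/4}}|\mathfrak h|>K_2]\le p_0$. For each small $\ve$ there is then a harmonic function $\mathfrak h_0$, bounded by $K_2$ on $B_{3/4}$, for which $\mathsf A(\ve,c)^{\mathrm c}$ has conditional probability at least $p_0$. Apply (F4) with $f$ equal to $\mathfrak h_0-\mathfrak h$ times a fixed cutoff function that is $1$ on $B_{1/2}$ and supported in $B_{2/3}$.
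\end{proof}

Next we show that a shortcut can be made unavoidable by adding a smooth function. Fix a countable family of smooth functions $\varphi:B_1\to[0,1]$ such that, for every compact set inside an open subset of $B_1$, some member equals $1$ on the former and has compact support in the latter. Let $f_1,f_2,\dots$ enumerate the functions $\Theta(\varphi-\varphi')$ with $\Theta\in\mathbb N$ and $\varphi,\varphi'$ in this family.

Fix $K,K_1\ge1$ and $\zeta\in(0,\frac14]$. For $a,b\in\partial B_1$, let $\mathsf G(a,b,\ve,m)$ be the set of fields with the following three properties.
\begin{enumerate}[(G1)]
\item $D(a,b;B_2)<1/K_1$.
\item Every path in $B_2$ of length at most $D(a,b;B_2)$, whose endpoints lie on $\partial B_1$ and are at least $\zeta$ apart, has a subpath $\pi\subset B_1$ with endpoints $u',v'$ such that $\len\pi\ge1/m$ and $D^\ve_{B_1}(u',v')\le c'\len\pi$.
\item $D(u,v;B_3)<1/(K^2K_1)$ for all $u,v\in\overline B_2$ with $|u-v|\le1/m$.
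\end{enumerate}
Let $\mathsf H_m$ be the following local event: for every $\ve\le1/m$ for which $\mathsf A(\ve,c)$ fails, and all $a,b\in\partial B_1$ with $|a-b|\ge\zeta$, there is $j\le m$ with $\hat h+f_j\in\mathsf G(a,b,\ve,m)$.

\begin{lemma}\label{lem:gate}
$\PP[\mathsf H_m]\to1$ as $m\to\infty$.
\end{lemma}

\begin{proof}
The events $\mathsf H_m$ increase with $m$. Fix a realisation of $h=\hat h$ for which the almost sure statements above hold, and suppose that all $\math\mathsf H_m$ fail. Let $\ve_m,a_m,b_m$ witness this. Along a subsequence, $a_m\to a$, $b_m\to b$ and $D^{\ve_m}\to\tD$ as in Lemma~\ref{lem:limit}. We shall find one function $f=f_j$ with $h+f\in\mathsf G(a_m,b_m,\ve_m,m)$ for all large $m$, which is a contradiction.

Choose $\eta\in(0,1/K_1)$ such that every path in $\overline B_2$ of diameter at least $\zeta/8$ has $D$-length at least $\eta$.

\emph{Step 1: a shortcut.} Since $\mathsf A(\ve_m,c)$ fails, cutting $\partial B_{1/4}$ into small arcs and using \eqref{eq:hit} gives $u_m\in\overline B_{1/8}$ and $v_m\in\partial B_{1/4}$ with
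\[
 D^{\ve_m}_{B_{3/8}}(u_m,v_m)\le cD(u_m,v_m;B_{1/2})+o(1).
\]
By Lemma~\ref{lem:limit}(iii) there are $u_0\neq v_0$ with $\tD(u_0,v_0;B_{1/2})<c'D(u_0,v_0;B_{1/2})$. Hence some simple arc in $B_{1/2}$ has $\tD$-length less than $c'$ times its $D$-length. Subdividing it finely, we find a simple arc $\sigma\subset B_{1/2}$, with endpoints $u,v$ and $\tD$-length $\tilde l$, such that
\begin{equation}\label{eq:sigma}
 \tilde l<c'D(u,v),\qquad \len\sigma<\eta/2 .
\end{equation}
By the Schoenflies theorem, $\sigma$ extends to a simple arc $\Gamma=\Gamma_1\cup\sigma\cup\Gamma_2$ in $\overline B_1$, where $\Gamma_1$ joins $a$ to $u$, $\Gamma_2$ joins $v$ to $b$, and both are radial outside $B_{1/2}$.

\emph{Step 2: the function $f$.} We shall take first $s$ small, then $\Theta$ large, and finally $m$ large. Put $\Gamma_i'=\Gamma_i\cap\overline B_{1-2s}$. Let $T_i$ be its open $s/2$-neighbourhood and $A_i$ its closed $s$-neighbourhood. The sets $A_1$ and $A_2$ are disjoint. Choose $\varphi'$ equal to $1$ on $T_1\cup T_2$ and supported in the interior of $A_1\cup A_2$. Choose $\varphi$ equal to $1$ on $\overline B_{3/4}\cap\{\dist(\cdot,\Gamma)\ge4s\}$ and supported in $B_{7/8}\cap\{\dist(\cdot,\Gamma)>3s\}$. Set $f=\Theta(\varphi-\varphi')$.

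Let $\Delta_s<\infty$ bound the diameter of $\Gamma_i'$ in $D(\cdot,\cdot\,;T_i)$ for $i=1,2$. Using (F3) near $a$ and $b$, we get
\[
 D_{h+f}(a,b;B_2)\le Cs^\chi+2e^{-\xi\Theta}\Delta_s+\len\sigma<\eta .
\]
The strict inequality persists for $a_m,b_m$, which gives (G1). Property (G3) holds for large $m$ by continuity.

\emph{Step 3: proof of (G2).} Consider a path as in (G2), with endpoints $a',b'$. Its $D_{h+f}$-length is less than $\eta$, and $f\ge0$ outside $A_1\cup A_2$. So it meets $A_1\cup A_2$ within distance $\zeta/8$ of $a'$. As $\Gamma$ is radial near $\partial B_1$, meeting $A_1$ there forces $|a'-a|<\zeta/2$, and meeting $A_2$ forces $|a'-b|<\zeta/2$. The same holds for $b'$. Since $|a'-b'|\ge\zeta$, the path meets both $A_1$ and $A_2$.

Let $\pi$ be a subpath from a point $u'\in A_1$ to a point $v'\in A_2$ that otherwise avoids both sets. Then $f\ge0$ on $\pi$, and so $\diam\pi<\zeta/8$. Outside $B_{1/2}$ the arcs $\Gamma_1$ and $\Gamma_2$ are at least $\zeta/2$ apart, hence $\pi\subset B_{3/4}$. Moreover, $\pi$ stays within $5s$ of $\Gamma$. Otherwise it would contain a piece of diameter $s$ on which $f=\Theta$, and it would be too long.

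Any Hausdorff limit of such paths $\pi$ as $s\to0$ is a connected subset of $\Gamma$ meeting $\Gamma_1$ and $\Gamma_2$. It therefore contains $u$ and $v$. Hence, uniformly in $\pi$,
\begin{equation}\label{eq:long}
 \len_{h+f}\pi\ge D(u,v)-o(1)\qquad\text{as }s\to0 .
\end{equation}
On the other hand, join $u'$ to $\Gamma_1'$ by means of (F3), proceed through $T_1$, $\sigma$ and $T_2$, and end at $v'$ in the same way. All this takes place in the open set $B_1\cap\{\dist(\cdot,\Gamma)<3s\}$, where $f\le0$, and $f=-\Theta$ on $T_1\cup T_2$. By \eqref{eq:triangle}, monotonicity, \eqref{eq:const} and Lemma~\ref{lem:limit}(ii),
\[
 \limsup_{m\to\infty}\ \sup_{u'\in A_1,\,v'\in A_2}D^{\ve_m}_{h+f,B_1}(u',v')\le\tilde l+Cs^\chi+2c_2e^{-\xi\Theta}\Delta_s .
\]
Together with \eqref{eq:sigma} and \eqref{eq:long}, this proves (G2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dist}(ii)]
Fix $x\ne y$ and put
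\[
 l=D(x,y),\qquad Z_\ve=\kappa_+-D^\ve(x,y)/l .
\]
We shall find $\eta_0>0$, independent of $x$ and $y$, such that
\begin{equation}\label{eq:goal}
 (\eta_0-Z_\ve)^+\to0\qquad\text{in probability}.
\end{equation}
By asymptotic equicontinuity, \eqref{eq:kpm} then holds with $\kappa_+-\eta_0$ in place of $\kappa_+$. This is the desired contradiction.

\emph{Step 1: choice of constants.} Take $p$ and $K$ from Proposition~\ref{prop:cells} with $\eta=\frac12$. Choose $K_1$, then $\zeta$, then $m$, so that each of the following local events has probability at least $1-p/3$.
\begin{enumerate}[(E1)]
\item Both $D(\partial B_{1/8},\partial B_1)$ and $D(\partial B_1,\partial B_2)$ are at least $1/K_1$. Both $\sup_{B_{3/4}}|\mathfrak h|$ and $\sup_{u,v\in\overline B_1}D(u,v;B_3)$ are at most $K_1$.
\item $D(u,v;B_3)<1/K_1$ for all $u,v\in\overline B_1$ with $|u-v|<\zeta$.
\item $\Pi[\mathsf H_m^{\mathrm c}]\le p_1/2$, with $p_1$ from Lemma~\ref{lem:short}.
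\end{enumerate}
For (E3) we use Lemma~\ref{lem:gate} and Markov's inequality. Let $\mathsf E$ be the intersection of the three events. On $\mathsf E$ we have $\Pi[\mathsf H_m\setminus\mathsf A(\ve,c)]\ge p_1/2$ for small $\ve$. By a union bound over $j\le m$ and (F4), there is $p_2>0$ such that on $\mathsf E$,
\begin{equation}\label{eq:p2}
 \Pi[\mathsf G(a,b,\ve,m)]\ge p_2\qquad\text{whenever }|a-b|\ge\zeta,\ \ \ve\le\ve_1\wedge m^{-1}.
\end{equation}

\emph{Step 2: resampling.} We choose the additive constant $h_1(0)$ independent of $\hat h$, with density $\frac12e^{-|\cdot|}$. For a square $S$ with $s_S\le1/10$, let $h^S$ be obtained from $h$ by resampling the field in $B_S$ from its conditional law given the field outside. Thus $h^S$ has the same law as $h$, and $w_S$ is unchanged.

Let $G$ be the average over the unit circle of the zero-boundary part of the field in $B_S$. Under the zero-boundary GFF law, $G$ is a centred Gaussian variable whose variance is bounded uniformly in $S$. By Bayes' formula, the conditional law of the zero-boundary part has a density with respect to that law which is proportional to $e^{-|G+G_0|}$, where $G_0$ is determined by the field outside. This density is at least $e^{-|G|}/C$. So \eqref{eq:p2} holds for the rescaled field $(h^S)_S$, conditionally on $h$ and on the event $\mathsf E_S$, with a constant $p_3>0$ in place of $p_2$.

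\emph{Step 3: candidates and shortcuts.} Fix $\de>0$. We consider only the finitely many squares in $B_{1/\de}$ with side in $[\de^{\beta+1},1/10]$. Call $S$ a \emph{candidate} if $\mathsf E_S$ occurs, $\de/K\le w_S\le K\de$, $x,y\notin2\overline B_S$, and some geodesic from $x$ to $y$ meets $S$. Let $J$ be the number of candidates.

By Lemma~\ref{lem:count}(ii), applied to the union of their discs, a geodesic meets at least $l/\de-1$ cells. By Proposition~\ref{prop:cells},
\begin{equation}\label{eq:many}
 \pi_\de:=\PP\big[J<l/(4\de)\ \text{ or }\ l<\sqrt\de\,\big]\longrightarrow0\qquad(\de\to0).
\end{equation}

Say that $S$ \emph{carries a shortcut} if the following two conditions hold.
\begin{enumerate}[(a)]
\item Every geodesic from $x$ to $y$ has a segment in $B_S$ whose endpoints satisfy $D(u',v')\ge\de/(Km)$ and $D^\ve(u',v')\le c'D(u',v')$.
\item $D(\partial B_S,\partial\,2B_S)\ge\de/(KK_1)$, whereas $D(u,v)<\de/(KK_1)$ for all $u,v\in2\overline B_S$ with $|u-v|\le10s_S/m$.
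\end{enumerate}
Let $J'$ be the number of such squares. If two of them have intersecting discs, then by (b) their sides differ by a factor of at most $4m$. So the segments in (a) cover each point of a given geodesic a bounded number of times, and a fixed proportion of them are pairwise disjoint. Apply \eqref{eq:triangle}, using (a) on these segments and \eqref{eq:kpm} on the pieces between them. As $c'<\kappa_+$, this gives
\begin{equation}\label{eq:few}
 \de J'/l\le C_2,\qquad \de J'/l\le C_2Z_\ve+o(1).
\end{equation}
Here and below, $o(1)$ tends to $0$ in probability as $\ve\to0$ with $\de$ fixed, and $C_2,C_3$ do not depend on $x,y,\de,\ve$.

\emph{Step 4: resampling a candidate creates a shortcut.} Let $S$ be a candidate, $B=B_S=B(z,r)$ and $w=w_S$. We mark the quantities associated with $h^S$ by a superscript $S$. Let $a,b\in\partial B$ be points that are $D$-closest to $x$ and $y$ respectively, and put $\Sigma=D(x,a)+D(y,b)$. The distances from $x$ and $y$ to $\partial B$ are not affected by the resampling.

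A geodesic crosses $B\setminus\frac18B$ twice, so $\Sigma\le l-2w/K_1$ by (E1). Hence $D(a,b)\ge2w/K_1$, and $|a-b|\ge\zeta r$ by (E2). By Step~2, for small $\ve$, with conditional probability at least $p_3$ given $h$ we have
\begin{equation}\label{eq:success}
 (h^S)_S\in\mathsf G\big((a-z)/r,\,(b-z)/r,\,\ve/w,\,m\big).
\end{equation}

Assume \eqref{eq:success}. By (G1),
\[
 l^S\le\Sigma+D^S(a,b;2B)<l-w/K_1 .
\]
So every $D^S$-geodesic from $x$ to $y$ meets $\overline B$. Let $a'$ and $b'$ be its first and last points in $\overline B$. Its two outer parts have the same length for both fields, and this length is at least $\Sigma$ in total. The middle part therefore has length at most $D^S(a,b;2B)<w/K_1$, and it stays in $2B$ by (E1). Moreover, $D(a',b')\ge l-l^S>w/K_1$, so $|a'-b'|\ge\zeta r$ by (E2). Now (G2) gives (a), while (E1) and (G3) give (b). Thus $S$ carries a shortcut for $h^S$.

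We also need to know that $Z_\ve$ changes little. Let $\tD$ and $\tD^S$ be limits for $h$ and $h^S$ along a common subsequence. By Lemma~\ref{lem:limit}(i), they assign the same length to paths outside $\overline B$. Cutting a $\tD^S$-geodesic at its first and last visits to $\overline B$ and using (E1), we get $\tD(x,y)\le\tD^S(x,y)+c_2KK_1\de$. Since $l^S\le l$, it follows that
\begin{equation}\label{eq:stable}
 Z^S_\ve\le Z_\ve+C_3\sqrt\de+o(1)
\end{equation}
on the event that $S$ is a candidate, \eqref{eq:success} holds and $l\ge\sqrt\de$.

\emph{Step 5: counting.} Let $\eta>0$ and $\eta'=\eta+2C_3\sqrt\de$. We use in turn \eqref{eq:many}, then Step~4 together with the fact that $h^S$ has the law of $h$, and finally \eqref{eq:few}:
\begin{align*}
 \tfrac14\big(\PP[Z_\ve<\eta]-\pi_\de\big)
 &\le\sum_S\EE\big[\de/l\,;\ S\text{ is a candidate},\ l\ge\sqrt\de,\ Z_\ve<\eta\big]\\
 &\le\frac1{p_3}\sum_S\EE\big[\de/l\,;\ S\text{ carries a shortcut},\ Z_\ve\le\eta'\big]+o(1)\\
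 &\le\frac{C_2\,\eta'}{p_3}\,\PP[Z_\ve\le\eta']+o(1).
\end{align*}
By Theorem~\ref{thm:dist}(i), the variables $Z_\ve$ are tight as $\ve\to0$. Let $Z$ be a subsequential limit in law. Letting first $\ve\to0$ and then $\de\to0$, we obtain
\[
 \PP[Z<\eta]\le\frac{4C_2\,\eta}{p_3}\,\PP[Z\le\eta].
\]
Hence $\PP[Z\le\eta]=0$ at every continuity point $\eta<\eta_0:=p_3/(4C_2)$. This proves \eqref{eq:goal}. So $\kappa_-=\kappa_+=:\kappa$.
\end{proof}

\section{Heat kernel bounds and Varadhan's formula}\label{sec:hk}

We now pass from the resolvent to the heat kernel. With $\kappa$ from Theorem~\ref{thm:dist}, set
\[
 \Phi_t(x,y)=\Big(\frac{D(x,y)^d}{t}\Big)^{1/(d-1)},\qquad
 \kappa_*=\max_{a>0}\,(\kappa a^{1/d}-a)=(d-1)\Big(\frac\kappa d\Big)^{d/(d-1)} .
\]

\begin{theorem}\label{thm:hk}
Let $\ga\in(0,2)$. There are constants $c_3,c_4\in(0,\infty)$, depending only on $\ga$, such that the following hold.
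\begin{enumerate}[(i)]
\item Almost surely, for every compact $\cK\subset\C$, all small $t$ and all $x,y\in\cK$ with $D(x,y)\ge t^{1/d}\log^8(1/t)$,
\[
 \exp\big(-c_3\Phi_t(x,y)\big)\;\le\;p_t(x,y)\;\le\;\exp\big(-c_4\Phi_t(x,y)\big).
\]
\item For every compact $\cK'\subset\{(x,y)\in\C^2:x\ne y\}$, as $t\to0$,
\[
 \sup_{(x,y)\in\cK'}\Big|t^{1/(d-1)}\log p_t(x,y)+\kappa_*D(x,y)^{d/(d-1)}\Big|\longrightarrow0\qquad\text{in probability}.
\]
\end{enumerate}
\end{theorem}

\begin{remark}
(i) In the range of part (i), any power of $t$ in front of the exponential can be absorbed into the constants. Closer to the diagonal the theorem makes no claim. For that regime we refer to \cite{AK16} and, when $\ga=\sqrt{8/3}$, to \cite{AKKM25}.

(ii) Part (ii) recovers the metric $D$ from the diffusion. As $D$ is defined only up to a deterministic factor, one may normalise it by $\kappa_*=1$. We do not prove that the convergence is almost sure.
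\end{remark}

\subsection{Regularity in time}
The following lemma converts bounds on time integrals of $p_t$ into pointwise bounds.

\begin{lemma}\label{lem:time}
Almost surely, for every compact $\cK$ there is $C<\infty$ such that for all $x,y\in\cK$ and $0<s\le t\le\frac12$,
\begin{align}
 p_t(x,y)&\le Ct^{-3}\int_0^tp_u(x,y)\,du+Ct^{-4}2^{-1/t},\label{eq:up}\\
 p_t(x,y)&\ge\big(s^4p_s(x,y)/C\big)^{q},\qquad q=\frac{t-s^2}{s-s^2}.\label{eq:low}
\end{align}
\end{lemma}

\begin{proof}
By the Chapman--Kolmogorov equation,
\[
 \int_0^\infty ue^{-u}p_u(x,x)\,du=\int g_1(x,z)^2\,\mu(dz).
\]
The right-hand side is bounded on $\cK$, by Lemma~\ref{lem:pot}(ii), (F3) and $\int g_1(x,\cdot)\,d\mu\le1$. Since $u\mapsto p_u(x,x)$ is nonincreasing, $p_u(x,x)\le Cu^{-2}$ for $u\le1$. With $P_u$ the semigroup of $X$ on $L^2(\mu)$, we have for $u>2\tau$,
\begin{equation}\label{eq:spectral}
 p_u(x,y)=\big\langle p_\tau(x,\cdot),P_{u-2\tau}\,p_\tau(y,\cdot)\big\rangle .
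\end{equation}

By the spectral theorem, $u\mapsto p_u(x,y)$ is thus analytic and bounded by $Ct^{-2}$ on the complex disc with centre $3t/4$ and radius $t/2$. On $I=[t/2,t]$ it differs from its Taylor polynomial $T$ of degree $n=\lceil1/t\rceil$ by at most $Ct^{-2}2^{-n}$. Expansion in Legendre polynomials gives $\sup_I|T|\le(n+1)^2|I|^{-1}\int_I|T|$, and \eqref{eq:up} follows.

For \eqref{eq:low} we use an inequality of Sa\u glam \cite{Sa18}. If $A$ is a symmetric matrix with nonnegative entries, $f,g$ are nonnegative unit vectors, and $k\ge j$ are positive integers of the same parity, then
\[
 \langle f,A^kg\rangle^j\ge\langle f,A^jg\rangle^k .
\]
Let $\pi_n$ be the orthogonal projections of $L^2(\mu)$ onto the spans of the indicators of finitely many disjoint sets, chosen so that $\pi_n\to\mathrm{Id}$ strongly. Apply the inequality to $A=\pi_nP_u\pi_n$ and let $n\to\infty$. By continuity in time, $\langle f,P_bg\rangle\ge\langle f,P_ag\rangle^{b/a}$ for all $b\ge a>0$ and all nonnegative unit vectors $f,g\in L^2(\mu)$. Insert this into \eqref{eq:spectral} with $2\tau=s^2$. The product of the norms of $p_\tau(x,\cdot)$ and $p_\tau(y,\cdot)$ is at most $Cs^{-4}$, and \eqref{eq:low} follows.
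\end{proof}

\subsection{Proof of Theorem~\ref{thm:hk}}
Write $\Phi=\Phi_t(x,y)$ and $\nu(du)=t\,p_{tu}(x,y)\,du$. For $a>0$ and $\la=a\Phi/t$ we have $\la^{1/d}D(x,y)=a^{1/d}\Phi$. Define $\Psi(a)$ by
\[
 e^{-\Phi\Psi(a)}=g_\la(x,y)=\int_0^\infty e^{-a\Phi u}\,\nu(du).
\]
Then, for all $a,u>0$ and $0<b<a$,
\begin{equation}\label{eq:chernoff}
 \nu[0,u]\le e^{\Phi(au-\Psi(a))},\qquad
 \int_u^\infty e^{-a\Phi v}\,\nu(dv)\le e^{-\Phi(bu+\Psi(a-b))}.
\end{equation}
In both parts of the theorem we have $\log^8(1/t)\le\Phi\le Ct^{-1/(d-1)}$. As $d>2$, the powers of $t$ and the last term in \eqref{eq:up} are negligible on the scale $e^{\pm\Phi}$.

\smallskip
(i) By Theorem~\ref{thm:dist}(i), for each fixed $a$ and all small $t$, uniformly in $x$ and $y$,
\[
 \tfrac12c_1a^{1/d}\le\Psi(a)\le2c_2a^{1/d}.
\]
The upper bound follows from \eqref{eq:up} and the first inequality in \eqref{eq:chernoff}, with $u=1$ and $a$ small.

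For the lower bound, fix $a$ with $a/2>3c_2a^{1/d}$, and then $u_0<1$ with $\frac12c_1u_0^{-1/d}-1>3c_2a^{1/d}$. Use the second inequality in \eqref{eq:chernoff} with $u=1$ and $b=a/2$, and the first with $u=u_0$ and parameter $1/u_0$. They show that $[1,\infty)$ and $[0,u_0]$ contribute negligibly to $e^{-\Phi\Psi(a)}$. Hence $\nu[u_0,1]\ge\frac12e^{-\Phi\Psi(a)}$, and so $p_s(x,y)\ge\frac12e^{-\Phi\Psi(a)}$ for some $s\in[u_0t,t]$. Now apply \eqref{eq:low}, in which $q\le2/u_0$.

\smallskip
(ii) By Theorem~\ref{thm:dist}(ii) and the monotonicity in \eqref{eq:const}, every sequence $t\to0$ has a subsequence along which, almost surely,
\[
 \Psi(a)\to\Psi_0(a):=\kappa a^{1/d}\qquad\text{for every }a>0,
\]
uniformly in $(x,y)\in\cK'$. It suffices to argue along this subsequence. By \eqref{eq:up} and \eqref{eq:chernoff}, $\log p_t(x,y)\le-(\kappa_*-o(1))\Phi$.

Conversely, let $[u-\theta,u+\theta]\subset(0,1)$ and choose $a$ with $\Psi_0'(a)=u$. For small $b>0$,
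\[
 b(u+\theta)+\Psi_0(a-b)>\Psi_0(a),\qquad \Psi_0(a+b)-b(u-\theta)>\Psi_0(a).
\]
By the exponential Chebyshev inequality, the measure $e^{-a\Phi v}\nu(dv)$ thus has all but a vanishing fraction of its mass in $[u-\theta,u+\theta]$. So there is $s$ with $|s/t-u|\le\theta$ and
\[
 \log p_s(x,y)\ge-\big(\Psi_0(a)-a(u-\theta)+o(1)\big)\Phi .
\]
By \eqref{eq:low},
\[
 \log p_t(x,y)\ge-\Big(\frac{\Psi_0(a)-a(u-\theta)}{u-\theta}+o(1)\Big)\Phi .
\]
As $\theta\to0$ and $u\to1$, the fraction tends to $\kappa_*$. This completes the proof.\qed

\end{document}
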